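\documentclass{amsart}
\usepackage{amssymb}
\title{Local algebraicity of Green functions on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\one}{{\mathbf{1}}}
\newcommand{\MMM}{{\mathcal{M}}}
\newcommand{\UUU}{{\mathcal{U}}}
\newcommand{\XXX}{{\mathcal{X}}}
\newcommand{\QQQ}{{\mathcal{Q}}}
\newcommand{\KKK}{{\mathcal{K}}}
\newcommand{\PPP}{{\mathcal{P}}}
\newcommand{\ZZZ}{{\mathcal{Z}}}
\newtheorem{Proposition}[subsubsection]{Proposition}
\newtheorem{Lemma}[subsubsection]{Lemma}
\newtheorem{Theorem}{Theorem}

\begin{document}
\begin{abstract}
We study the Green function of a finitely supported irreducible random walk on a non-elementary hyperbolic group near its radius of convergence $R$. We show that it is a holomorphic function of $\sqrt{R-z}$ for every walk on a cocompact Fuchsian group, and on any hyperbolic group for an open set of walks containing the symmetric ones. In the aperiodic case the transition probabilities then have a complete asymptotic expansion with leading term $CR^{-n}n^{-3/2}$. On surface groups this proves the non-symmetric local limit theorem predicted by Gou\"ezel and Lalley.
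\end{abstract}
\maketitle
\tableofcontents

\section{Statement of the theorem and introduction}

We prove the following theorem.

\begin{Theorem}\label{Theorem:Main}
Let $\Gamma$ be a non-elementary hyperbolic group with a finite symmetric generating set $S\ni e$. Let $\MMM$ be the set of probability measures on $S$ whose support generates $\Gamma$ as a semigroup. There is an open set $\UUU\subset\MMM$ with the following properties.
\begin{enumerate}
\item[(I)] $\UUU$ contains every symmetric measure in $\MMM$.
\item[(II)] $\UUU=\MMM$ if $\Gamma$ is a cocompact Fuchsian group.
\item[(III)] Let $\mu\in\UUU$, and let $R$ be the radius of convergence of the Green function $G_z(x)=\sum_n\mu^{*n}(x)z^n$. In a neighborhood of $R$ not depending on $x\in\Gamma$ there is a convergent expansion
$$G_z(x)=\sum_{k=0}^\infty h_k(x)(R-z)^{k/2},\qquad h_1(x)<0.$$
\item[(IV)] If moreover $\mu$ is aperiodic, then for some $\epsilon>0$ every $G_z(x)$ continues holomorphically to $\{|z|<R+\epsilon\}\setminus[R,\infty)$, and for every $J\geq1$
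$$\mu^{*n}(x)=R^{-n}n^{-3/2}\left(\sum_{j=0}^{J-1}\frac{c_j(x)}{n^j}+O_{x,J}(n^{-J})\right),\qquad c_0(x)>0.$$
\end{enumerate}
\end{Theorem}

We call property (III) {\em local algebraicity}: near $R$ the Green function is quadratic over the ring of convergent power series. The set $\UUU$ consists of the measures that satisfy Ancona's inequality up to $z=R$. Definitions are collected in \S\ref{section:Background}.

In the presence of freeness, Green functions are algebraic outright. Aomoto \cite{Aomoto} proved this for a general class of walks on free groups, Woess \cite{Woess87} for virtually free groups, and Anderson \cite{Anderson} for matrix polynomials in free random variables with algebraic laws. The asymptotics of the moments depend on the branch points of these functions. Anderson leaves the recovery of branch points as an open problem and points to the local limit theorems of random walk theory as a model. Theorem \ref{Theorem:Main} pursues that question for random walks on groups that need not be virtually free. There one does not expect a polynomial equation at all \cite{GouezelLalley}. The theorem says that the dominant singularity is an algebraic branch point nonetheless.

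The closest earlier results are these.
(i) On free groups the law $R^{-n}n^{-3/2}$ was proved by Gerl and Woess \cite{GerlWoess} for nearest neighbor walks and by Lalley \cite{Lalley93} for finitely supported walks, with no symmetry assumption. Chevalier \cite{Chevalier} gives asymptotic expansions in that setting. These proofs use finite polynomial systems.
(ii) For {\em symmetric} walks the leading term was obtained by Gou\"ezel and Lalley \cite{GouezelLalley} on cocompact Fuchsian groups and by Gou\"ezel \cite{Gouezel} on all non-elementary hyperbolic groups. They determine the behavior of $G_r'$ for real $r\uparrow R$ by thermodynamic formalism, and then apply a Tauberian argument that needs self-adjointness.
(iii) Gou\"ezel and Lalley expect the same law for {\em non-symmetric} walks on hyperbolic groups. For cocompact Fuchsian groups, Gou\"ezel \cite{Gouezel} proves Ancona's inequality without symmetry and obtains the law in a Ces\`aro-averaged form.

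As far as we know, the leading term in (IV) is new for non-symmetric walks on surface groups and on general hyperbolic groups, and the continuation and the full expansion are new even for symmetric walks. We do not settle the prediction in (iii) for all walks on all hyperbolic groups, because we do not know whether $\UUU=\MMM$ always. We reduce that question to the finiteness of one exponential moment; see \eqref{equation:Criterion}.

The outline of our argument is the classical one of \cite{Lalley93}, whose first two steps are also those of \cite{Anderson}: find equations for the Green function, check a Jacobian condition, and expand in a Newton--Puiseux series. On a tree the equations come from cutting paths at finite separating sets. A one-ended group has no such sets, so we cut along infinite walls whose contribution decays exponentially away from a geodesic. This expresses the Green function at distance $n$ quadratically, and mainly through its values at distance $n/2$. The linearization is therefore compact, and the infinite system reduces to a finite analytic one. Our equations have coefficients of both signs, so Perron--Frobenius theory does not determine the ramification. We instead show that every other solution stays at distance at least a constant times $\sqrt{R-z}$ from the Green function, which leaves room for only two sheets.

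Several ingredients are borrowed. Reduction of an infinite system of generating functions to finite dimension appears in \cite{Lalley04}. Our equations are instances of the geometric resolvent identity of spectral theory. Lemma \ref{Lemma:Spheres} is Gou\"ezel's, and Lemma \ref{Lemma:Tripod} is the easy half of the differential inequality of \cite{GouezelLalley,Gouezel}. We reprove both because we need uniformity in $\mu$. The induction in Lemma \ref{Lemma:ThetaToAncona} follows Ancona \cite{Ancona} as adapted in \cite{GouezelLalley}, and measuring paths by a Floyd-type length is an idea used in \cite{GGPY}. Lemma \ref{Lemma:Circle} goes back to Cartwright \cite{Cartwright}. Statement (II) is Gou\"ezel's inequality for Fuchsian groups, which we quote.

The paper is organized as follows. In \S\ref{section:Background} we reduce Theorem \ref{Theorem:Main} to two propositions. In \S\ref{section:APriori} we prove two estimates valid for all walks, and in \S\ref{section:Ancona} we show that $\UUU$ is open. In \S\ref{section:Equations} we write down the quadratic equations. We derive a Newton--Puiseux expansion from them in \S\ref{section:Puiseux} and separate their solutions in \S\ref{section:Separation}. The proof ends in \S\ref{section:Endgame}.

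\section{Background for the theorem and a reduction of its proof}\label{section:Background}

\subsection{Random walks}

\subsubsection{Notation}
Let $|x|$ be the word length with respect to $S$, and let $d(x,y)=|x^{-1}y|$. We regard a function $g$ on $\Gamma$ also as the kernel $g(x,y)=g(x^{-1}y)$. Fix $\mu\in\MMM$. It is {\em symmetric} if $\mu(x)=\mu(x^{-1})$ for all $x$, and {\em aperiodic} if $\mu^{*n}(e)>0$ for all large $n$. A {\em path} $\omega=(\omega_0,\dots,\omega_n)$ has steps in $S$ and has weight
$$w_z(\omega)=z^n\prod_{j=1}^n\mu(\omega_{j-1},\omega_j).$$
Thus $G_z(x,y)$ is the total weight of the paths from $x$ to $y$. The radius of convergence $R\in[1,\infty)$ does not depend on $x,y$. Since $\Gamma$ is non-amenable, $G_R(x)<\infty$ for all $x$, by a theorem of Guivarc'h \cite[Thm. 7.8]{WoessBook}.

\subsubsection{Elementary inequalities}
Throughout, $r$ is real and $1/4\leq r\leq R$. Splitting paths at their first visit to $m$ gives
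\begin{equation}\label{equation:Super}
G_r(x,m)G_r(m,y)\leq G_r(e)\,G_r(x,y).
\end{equation}
Any $x$ can be joined to any $y$ by a path of weight at least $C^{-d(x,y)}$. This gives Harnack's inequality
\begin{equation}\label{equation:Harnack}
G_r(x,y)\leq C^{d(x,x')+d(y,y')}G_r(x',y').
\end{equation}
We put
$$H_r(x)=G_r(x)G_r(x^{-1}),\qquad \sigma_n(r)=\sum_{|x|=n}H_r(x),$$
$$\eta(r)=\sum_n\sigma_n(r)=\sum_n(n+1)\mu^{*n}(e)r^n.$$
For $r<R$ we have $1\leq\eta(r)<\infty$.

\subsubsection{Constants}
The letters $C,c$ denote positive constants that may change from line to line. They do not depend on $r$ or on group elements unless we say so. In \S\ref{section:APriori} and in Lemmas \ref{Lemma:ThetaToAncona} and \ref{Lemma:Operator} they depend on $\mu$ only through the lower bound $C^{-d(x,y)}$ above and an upper bound for $R$. They are therefore locally uniform on $\MMM$.

\subsection{Hyperbolic groups}
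See \cite[Chap. III.H]{BH} for the basic theory.

\subsubsection{Gromov products}
Write $(x|y)_m=\frac12(d(x,m)+d(y,m)-d(x,y))$ and $(x|y)=(x|y)_e$. Fix $\delta\geq1$ such that always
\begin{equation}\label{equation:FourPoint}
(x|y)_m\geq\min\{(x|u)_m,(u|y)_m\}-\delta.
\end{equation}
Up to a bounded error, $(x|y)_m$ is the distance from $m$ to any geodesic from $x$ to $y$. Every triple of points has a {\em center}, meaning a point at which its three Gromov products are bounded by a constant. For each value of that constant, the number of centers is bounded.

\subsubsection{The visual metric}
Fix $\kappa>0$ with $e^{\kappa\delta}\leq2$. By \eqref{equation:FourPoint} and Frink's chain construction \cite[\S2.2]{BS}, there is a metric $\varrho$ on $\Gamma$ such that
\begin{equation}\label{equation:Visual}
\tfrac14e^{-\kappa(u|v)}\leq\varrho(u,v)\leq e^{-\kappa(u|v)}\qquad(u\neq v).
\end{equation}

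\subsubsection{Rapid decay}\label{subsubsection:RD}
There is a constant $A$ such that every function $f$ supported in $\{|x|\leq n\}$ defines a kernel of norm at most $A(1+n)^A\|f\|_2$ on $\ell^2(\Gamma)$ \cite{dlH,Jolissaint}.

\begin{Lemma}\label{Lemma:Twist}
There are a finite set $\Sigma\subset\Gamma$ and a constant $C$ with the following property. For all $w_1,w_2,w_3\in\Gamma$ there exist $\tau_1,\tau_2,\tau_3\in\Sigma$ such that $(\tau_iw_i|\tau_jw_j)\leq C$ for $i\neq j$.
\end{Lemma}
\proof All orbits in the compact space $\overline\Gamma=\Gamma\cup\partial\Gamma$ are infinite, because $\Gamma$ is non-elementary. So for each $(\xi_1,\xi_2,\xi_3)\in\overline\Gamma^3$ we can choose $\tau_i$ making the points $\tau_i\xi_i$ distinct. The products $(\tau_iw_i|\tau_jw_j)$ are then bounded for $(w_1,w_2,w_3)$ in a neighborhood of that triple. Finitely many such neighborhoods cover $\overline\Gamma^3$. \qed

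\subsection{Ancona's inequality}
We say that $\mu$ is {\em regular} if for every $D$ there is $C_D$ such that
\begin{equation}\label{equation:Ancona}
G_r(x,y)\leq C_D\,G_r(x,m)G_r(m,y)\qquad\mbox{whenever }(x|y)_m\leq D,
\end{equation}
for all $1\leq r\leq R$. By \eqref{equation:Harnack} it is enough to require this for $m$ on a geodesic from $x$ to $y$. By stability of quasigeodesics the notion does not depend on $S$. We define $\UUU$ to be the set of regular measures.

We quote one result about $\UUU$ \cite[Appendix A]{Gouezel}: {\em on a cocompact Fuchsian group, every finitely supported probability measure whose support generates the group as a semigroup is regular.} This is statement (II).

\subsection{Division of the proof into two propositions}

\begin{Proposition}\label{Proposition:Open}
The set $\UUU$ is open in $\MMM$ and contains every symmetric measure. For $\mu\in\UUU$, inequality \eqref{equation:Ancona} holds uniformly for $1/4\leq r\leq R$.
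\end{Proposition}

\begin{Proposition}\label{Proposition:SquareRoot}
Statement {\rm(III)} of Theorem \ref{Theorem:Main} holds for every regular $\mu$.
\end{Proposition}

The first is proved in \S\ref{section:APriori} and \S\ref{section:Ancona}, the second in \S\ref{section:Equations}--\S\ref{section:Endgame}. The rest of the circle of convergence is easy to handle.

\begin{Lemma}\label{Lemma:Circle}
Let $\mu$ be aperiodic, and let $|z_0|=R$ with $z_0\neq R$. Then all $G_z(x)$ continue holomorphically to a common neighborhood of $z_0$.
\end{Lemma}
\proof Choose $k$ with $\alpha=\mu^{*k}(e)>0$ and $z_0^k\neq R^k$. One of any two large consecutive integers will do. Since $G_R(e)<\infty$, we have $\alpha R^k<1$. With $\nu=\mu^{*k}-\alpha\one_e\geq0$,
$$G_z=\sum_{i=0}^{k-1}z^i\mu^{*i}*\sum_{j=0}^\infty\frac{z^{kj}}{(1-\alpha z^k)^{j+1}}\,\nu^{*j}\qquad(|z|\leq R).$$
The inner series has nonnegative terms at $z=R$ and converges there. Since $|1-\alpha z_0^k|>1-\alpha R^k$, it converges uniformly near $z_0$. \qed

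\subsubsection{Deduction of Theorem \ref{Theorem:Main}}
Statements (I), (II) and (III) are now accounted for. The continuation in (IV) follows from (III), Lemma \ref{Lemma:Circle} and compactness of the circle. The expansion in (IV) is then the standard transfer of a convergent expansion in $\sqrt{R-z}$ to the Taylor coefficients \cite[\S\S VI.2--VI.4]{FS}. It has $c_0(x)=-h_1(x)\sqrt{R}/(2\sqrt\pi)>0$.

\section{Two estimates valid for all walks}\label{section:APriori}
Neither symmetry nor regularity is assumed in this section.

\subsection{Sums over spheres}

\begin{Lemma}\label{Lemma:Spheres}
We have $\sigma_n(r)\leq C\,G_r(e)^2$ for all $n$.
\end{Lemma}
\proof By continuity we may assume $r<R$. Put $s_n=\sigma_n(r)/G_r(e)^2$. Then $s_0=1$ and $s_n\to0$, and $s_{n+1}\leq Cs_n$ by \eqref{equation:Harnack}.

Let $|u|=n$ and $|v|=m$. Lemma \ref{Lemma:Twist}, applied to $u^{-1}$ and $v$, gives $\tau\in\Sigma^{-1}\Sigma$ such that $x=u\tau v$ satisfies $\bigl||x|-n-m\bigr|\leq L$, where $L$ is a fixed integer. The point $u$ has length $n$ and lies near a geodesic from $e$ to $x$. So each $x$ arises from boundedly many pairs $(u,v)$. By \eqref{equation:Super} and \eqref{equation:Harnack}, $H_r(u)H_r(v)\leq CG_r(e)^2H_r(x)$. Hence
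$$s_ns_m\leq C\sum_{|k-n-m|\leq L}s_k\leq C's_{n+m-L}\qquad(n,m\geq L).$$
The sequence $s_{n+L}/C'$ is thus supermultiplicative. It tends to zero, so it is at most $1$ for $n\geq1$. \qed

\subsection{A modulus of continuity}

\begin{Lemma}\label{Lemma:Tripod}
Suppose that $r<r_1\leq R$ and $G_{r_1}(e)\leq M$. Then, with constants depending on $M$,
$$\eta(r)\leq C(r_1-r)^{-1/2}\quad\mbox{and}\quad G_{r_1}(x)-G_r(x)\leq C^{1+|x|}(r_1-r)^{1/2}.$$
\end{Lemma}
\proof Counting loops with two marked times gives
$$\frac{(r^2\eta(r))'}{2r}=\sum_n\binom{n+2}{2}\mu^{*n}(e)r^n=\sum_{x,y}G_r(e,x)G_r(x,y)G_r(y,e).$$
Given $w_1,w_2,w_3$, let $u_i=\tau_iw_i$ be as in Lemma \ref{Lemma:Twist}, and put $x=u_1^{-1}u_2$ and $y=u_1^{-1}u_3$. By \eqref{equation:Super} and \eqref{equation:Harnack}, the term indexed by $(x,y)$ is
$$G_r(u_1,u_2)G_r(u_2,u_3)G_r(u_3,u_1)\geq c\,H_r(w_1)H_r(w_2)H_r(w_3).$$
The point $u_1^{-1}$ is a center of $(e,x,y)$, so each $(x,y)$ arises boundedly often. Thus $Y=r^2\eta$ satisfies $Y'\geq cY^3$ below $r_1$. Integration gives $Y(r)^{-2}\geq2c(r_1-r)$, which is the first claim. The second follows by integrating
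$$rG_r'(x)\leq\sum_uG_r(e,u)G_r(u,x)\leq C^{|x|}\eta(r).\qed$$

\section{Stability of Ancona's inequality}\label{section:Ancona}
We show that regularity is equivalent to the finiteness of an exponential moment, and that this condition survives small changes of $\mu$.

\subsection{An exponential moment}
Put $V(u)=e^{-\kappa|u|/2}$ and $V(\omega)=\sum_{j=1}^nV(\omega_j)$. Define
$$M(r,\lambda)=\sum_{\omega:e\to e}w_r(\omega)e^{\lambda V(\omega)},\qquad
\theta(r)=\sup\{\lambda\geq0\mid M(r,\lambda)<\infty\}.$$
When finite, $M=1/(1-U)$, where $U(r,\lambda)<1$ is the same sum over first return loops. Each such loop has $V(\omega)\geq1$. Therefore $\theta(r)<\infty$, and
\begin{equation}\label{equation:MomentBound}
\theta(r)\geq\lambda>0\quad\Rightarrow\quad M(r,\lambda/2)\leq(1-e^{-\lambda/2})^{-1}.
\end{equation}
The function $\theta$ is nonincreasing, and $\theta(r)\geq\log(R/r)$ because $V\leq1$. By H\"older's inequality it is concave in $\log r$, so it is continuous on $(1/4,R)$.

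\begin{Lemma}\label{Lemma:ThetaToAncona}
Suppose that $\theta(r)\geq\lambda>0$. Then $G_r(e)\leq C$ and \eqref{equation:Ancona} holds at $r$, with constants depending on $\lambda$ but not otherwise on $r$.
\end{Lemma}
\proof The first claim follows from \eqref{equation:MomentBound}. We write $G$ for $G_r$.

We first bound detours. Let $(x|y)\leq\delta<n$, and let $\omega$ be a path from $x$ to $y$ avoiding the ball of radius $n$ about $e$. Then $x\neq y$, and by \eqref{equation:Visual}
$$\tfrac14e^{-\kappa\delta}\leq\varrho(x,y)\leq\sum_j\varrho(\omega_{j-1},\omega_j)\leq e^{\kappa}e^{-\kappa n/2}V(\omega).$$
Complete $\omega$ to a loop by fixed paths from $e$ to $x$ and from $y$ to $e$, and apply \eqref{equation:MomentBound}. After translation we obtain the following. If $(x|y)_m\leq\delta<n$, then the paths from $x$ to $y$ avoiding the ball of radius $n$ about $m$ have total weight at most
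\begin{equation}\label{equation:Detour}
C^{1+d(x,m)+d(m,y)}\exp(-ce^{\kappa n/2}).
\end{equation}

It suffices to prove \eqref{equation:Ancona} with middle point $e$. Put $\vartheta=\frac18e^{-\kappa D}$. Choose a large $n_0$ with $\sum_{j>n_0}e^{-\kappa j/8}\leq\vartheta$. Let $\PPP_N$ be the set of pairs $(x,y)$ such that
$$|x|+|y|\leq N\quad\mbox{and}\quad\varrho(x,y)\geq\vartheta+\sum_{n_0<j\leq|x|+|y|}e^{-\kappa j/8}.$$
Let $A_N$ be the least constant with $G(x,y)\leq A_NG(x,e)G(e,y)$ on $\PPP_N$. Every pair with $x\neq y$ and $(x|y)\leq D$ lies in some $\PPP_N$. Inequality \eqref{equation:Harnack} handles the pairs with $x=y$, for which $|x|\leq D$, and also bounds $A_{n_0}$. It remains to bound $A_N$ uniformly.

Take $(x,y)\in\PPP_N$ with $|x|+|y|=N>n_0$, and suppose $|x|\geq|y|$. Let $m$ be the point of length $\lceil|x|/2\rceil$ on a geodesic from $e$ to $x$. We have $(m|y)\leq(x|y)\leq\kappa^{-1}\log(1/\vartheta)$. So $(e|y)_m=|m|-(m|y)>\delta$ if $n_0$ is large. As $(e|x)_m=0$, inequality \eqref{equation:FourPoint} gives $(x|y)_m\leq\delta$.

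Let $\Omega$ be the ball of radius $|x|/4\geq N/8$ about $m$. Each $u\in\Omega$ has $|u|<|x|$ and $(u|x)\geq N/8$. Hence $\varrho(u,x)\leq e^{-\kappa N/8}$ and $(u,y)\in\PPP_{N-1}$. Let $\Phi(u)$ be the weight of the paths from $x$ to $u$ that meet $\Omega$ only at their endpoint. The paths from $x$ to $y$ that meet $\Omega$ have weight
\begin{align*}
\sum_{u\in\Omega}\Phi(u)G(u,y)&\leq A_{N-1}\sum_{u\in\Omega}\Phi(u)G(u,e)G(e,y)\\
&\leq A_{N-1}G(x,e)G(e,y).
\end{align*}
The remaining paths are bounded by \eqref{equation:Detour}, and $G(x,e)G(e,y)\geq C^{-N}$. If $|y|>|x|$, we argue in the same way with the last visit to a ball on a geodesic from $e$ to $y$. Thus
$$A_N\leq A_{N-1}+C^N\exp(-ce^{\kappa N/16}),$$
and the increments are summable. \qed

\subsection{The converse}
Put
$$\Lambda_r=\sup_{u,v}\frac{G_r(e,u)G_r(u,v)G_r(v,e)}{G_r(e,v)G_r(v,u)G_r(u,e)}.$$
If $\mu$ is symmetric, then $\Lambda_r=1$. If \eqref{equation:Ancona} holds at $r$, then $\Lambda_r\leq C_D^3G_r(e)^3$ for a fixed $D$. To see this, apply \eqref{equation:Ancona} to the numerator and \eqref{equation:Super} to the denominator at a center of $(e,u,v)$.

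For $0<\lambda\leq1$ let $V_\lambda=e^{\lambda V}-1\leq2\lambda V$, and define a kernel
$$T_{r,\lambda}(u,v)=\left(V_\lambda(u)V_\lambda(v)\frac{G_r(e,u)G_r(v,e)}{G_r(u,e)G_r(e,v)}\right)^{1/2}G_r(u,v).$$

\begin{Lemma}\label{Lemma:Operator}
The block of $T_{r,\lambda}$ with $|u|=i$ and $|v|=j$ has operator norm at most
$$C\lambda\,\Lambda_r^{1/2}\,G_r(e)\,e^{-\kappa(i+j)/8}.$$
If $\|T_{r,\lambda}\|<1$ on $\ell^2(\Gamma)$, then $\theta(r)\geq\lambda$.
\end{Lemma}
\proof On this block,
$$0\leq T_{r,\lambda}(u,v)\leq2\lambda e^{-\kappa(i+j)/4}\Lambda_r^{1/2}H_r(u^{-1}v)^{1/2}$$
and $|u^{-1}v|\leq i+j$. The first claim follows from \S\ref{subsubsection:RD} and Lemma \ref{Lemma:Spheres}. For the second, expand $e^{\lambda V(\omega)}=\prod_j(1+V_\lambda(\omega_j))$. This gives
\begin{align*}
M(r,\lambda)&\leq\sum_{k\geq0}\sum_{u_1,\dots,u_k}G_r(e,u_1)V_\lambda(u_1)G_r(u_1,u_2)\cdots V_\lambda(u_k)G_r(u_k,e)\\
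&=V_\lambda(e)^{-1}\sum_{k\geq0}T_{r,\lambda}^{k+1}(e,e),
\end{align*}
which is finite. \qed

\subsection{Proof of Proposition \ref{Proposition:Open}}
If $\mu$ is symmetric or regular, then $\Lambda_R<\infty$, so $\theta(R)>0$ by Lemma \ref{Lemma:Operator}. If $\inf_{r<R}\theta(r)>0$, then Lemma \ref{Lemma:ThetaToAncona} gives \eqref{equation:Ancona} uniformly for $1/4\leq r<R$, and hence also at $R$. Therefore
\begin{equation}\label{equation:Criterion}
\mu\mbox{ is regular}\quad\Leftrightarrow\quad\theta(R)>0\quad\Leftrightarrow\quad\inf_{r<R}\theta(r)>0.
\end{equation}
This proves everything except openness.

Let $\mu$ be regular. By Lemma \ref{Lemma:Operator} we can fix $\lambda\in(0,1]$ with $\|T_{r,\lambda}\|\leq1/2$ for all $r\in[1/4,R]$. Suppose that non-regular measures $\mu_k$ converge to $\mu$, and mark the objects attached to $\mu_k$ by the index $k$. We have $\theta_k(1/2)\geq\log2>\lambda/2$. By \eqref{equation:Criterion} and continuity there is $r_k\in[1/2,R_k)$ with
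$$\theta_k(r_k)=\lambda/2.$$
By Lemma \ref{Lemma:ThetaToAncona}, the numbers $G^{(k)}_{r_k}(e)$ and $\Lambda^{(k)}_{r_k}$ are bounded. Pass to a subsequence with $r_k\to r$. Fatou's lemma gives $r\leq R$.

Apply Lemma \ref{Lemma:Tripod} to $\mu_k$ at the points $(1-1/N)r_k$ and $r_k$, where $N\geq2$. It yields
$$\sum_{n\geq N}\mu_k^{*n}(x)r_k^n\leq C^{1+|x|}N^{-1/2}$$
uniformly in $k$. Hence $G^{(k)}_{r_k}\to G_r$ pointwise, and so $T^{(k)}_{r_k,\lambda}\to T_{r,\lambda}$ entrywise. The block bounds of Lemma \ref{Lemma:Operator} are summable and uniform in $k$, so the convergence holds in norm. For large $k$ we get $\|T^{(k)}_{r_k,\lambda}\|<1$ and thus $\theta_k(r_k)\geq\lambda$. This is a contradiction. \qed

\section{Quadratic equations for the Green function}\label{section:Equations}
From now on $\mu$ is a fixed regular measure. By Lemma \ref{Lemma:Spheres},
\begin{equation}\label{equation:SphereBound}
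\sigma_n(r)\leq C\qquad\mbox{for all $n$ and $r$.}
\end{equation}

\subsection{Walls}
For each $x\in\Gamma$ fix a geodesic $e=x_0,x_1,\dots,x_{|x|}=x$.

\subsubsection{Cutoff functions}
Put
$$\ell_x(u)=-\kappa^{-1}\log\left(\varrho(u,x)+e^{-\kappa|x|}\right).$$
By \eqref{equation:Visual}, the argument of the logarithm lies between $\frac14e^{-\kappa(u|x)}$ and $2e^{-\kappa(u|x)}$. So $|\ell_x(u)-(u|x)|\leq C$, and for $d(u,v)\leq1$ we have
\begin{equation}\label{equation:Gradient}
|\ell_x(u)-\ell_x(v)|\leq C\varrho(u,v)e^{\kappa(u|x)}\leq Ce^{-\kappa(|u|-(u|x))}.
\end{equation}
For an integer $0\leq s\leq|x|$ define
$$b_{x,s}(u)=\min\{1,\max\{0,\ell_x(u)-s\}\},$$
$$B_{x,s}(u,v)=\mu(u,v)\bigl(b_{x,s}(v)-b_{x,s}(u)\bigr).$$
Fix an integer $K>\delta$, independent of $x$ and $s$, such that $b_{x,s}(u)=0$ when $(u|x)\leq s-K+1$ and $b_{x,s}(u)=1$ when $(u|x)\geq s+K-1$. Then $B_{x,s}(u,v)$ vanishes unless $d(u,v)\leq1$ and both points lie in the {\em wall}
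$$W_{x,s}=\{u\in\Gamma\mid |(u|x)-s|\leq K\}.$$

\subsubsection{The Green function on a wall}
Let $u=x_sw\in W_{x,s}$. By \eqref{equation:FourPoint}, $(u|x_s)\geq s-K-\delta$. Therefore
\begin{equation}\label{equation:WallLength}
|u|-s\leq|w|\leq|u|-s+2K+2\delta.
\end{equation}
It follows that $(e|u)_{x_s}$ and $(u|x)_{x_s}$ are at most $2K+\delta$. So \eqref{equation:Ancona} gives
\begin{equation}\label{equation:WallAncona}
G_r(u)\leq CG_r(x_s)G_r(w),\qquad G_r(u,x)\leq CG_r(w^{-1})G_r(x_s,x).
\end{equation}
From \eqref{equation:Gradient} and \eqref{equation:WallLength} we get
\begin{equation}\label{equation:WallDecay}
|B_{x,s}(u,v)|\leq Ce^{-\kappa|w|}.
\end{equation}
Combining these with \eqref{equation:Super} and \eqref{equation:Harnack}, we obtain
\begin{equation}\label{equation:Key}
G_r(u)\,|B_{x,s}(u,v)|\,G_r(v,x)\leq C\,G_r(x)\,H_r(w)\,e^{-\kappa|w|}.
\end{equation}

\subsection{The system of equations}

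\subsubsection{A scale of Banach spaces}
Put $a=\kappa/10$. For $0\leq\alpha\leq a$ let $\XXX_\alpha$ be the Banach space of functions $g:\Gamma\to\CC$ with
$$\|g\|_\alpha=\sup_x\frac{|g(x)|}{e^{\alpha|x|}G_R(x)}<\infty.$$
For $|z|\leq R$ we have $\|G_z\|_0\leq1$, and each $G_z(x)$ is continuous in $z$. So $z\mapsto G_z$ is continuous from the closed disc into $\XXX_a$.

\subsubsection{Solutions}
We call $g\in\XXX_a$ a {\em solution at} $z$ if
\begin{align}
\label{equation:Linear} g&=\one_e+z\,g*\mu,\\
\label{equation:Quadratic}\bigl(b_{x,s}(y')-b_{x,s}(y)\bigr)\,g(y,y')&=z\sum_{u,v}g(y,u)B_{x,s}(u,v)g(v,y')
\end{align}
for all $x,s,y,y'$. For fixed $x,s,y,y'$, the general term of the last sum is at most a constant times $\|g\|_a^2H_R(u)e^{-8a|u|}$, by \eqref{equation:Harnack} and \eqref{equation:WallDecay}. In view of \eqref{equation:SphereBound}, each scalar equation in this system is a continuous polynomial in $(z,g)\in\CC\times\XXX_a$.

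\begin{Lemma}\label{Lemma:Solution}
For $|z|\leq R$, the function $G_z$ is a solution at $z$.
\end{Lemma}
\proof By continuity we may assume $|z|<R$. Equation \eqref{equation:Linear} is clear. Write $b=b_{x,s}$. For a path $\omega$ from $y$ to $y'$ we have $b(y')-b(y)=\sum_j(b(\omega_j)-b(\omega_{j-1}))$. Multiply by $w_z(\omega)$ and sum over $\omega$. The double sum converges absolutely, and splitting $\omega$ at its $j$th step gives \eqref{equation:Quadratic}. \qed

\subsubsection{Cutting at the midpoint}
For $|x|\geq2K$ put
$$\QQQ(g,h)(x)=\sum_{u,v}g(u)\,B_{x,\lfloor|x|/2\rfloor}(u,v)\,h(v,x),$$
and put $\QQQ(g,h)(x)=0$ otherwise. Taking $y=e$ and $y'=x$ in \eqref{equation:Quadratic}, we see that every solution at $z$ satisfies
\begin{equation}\label{equation:Midpoint}
g(x)=z\,\QQQ(g,g)(x)\qquad(|x|\geq2K).
\end{equation}

\begin{Lemma}\label{Lemma:Halving}
For $\alpha,\beta\in[0,a]$ we have $\|\QQQ(g,h)\|_{(\alpha+\beta)/2}\leq C\|g\|_\alpha\|h\|_\beta$.
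\end{Lemma}
\proof Let $s=\lfloor|x|/2\rfloor$ and $u=x_sw$. Both $|u|$ and $d(v,x)$ are at most $|x|/2+|w|+2$. By \eqref{equation:Key},
$$|\QQQ(g,h)(x)|\leq C\|g\|_\alpha\|h\|_\beta\,e^{(\alpha+\beta)|x|/2}\,G_R(x)\sum_wH_R(w)e^{-8a|w|}.$$
The last sum is finite by \eqref{equation:SphereBound}. \qed

\section{A Newton--Puiseux expansion}\label{section:Puiseux}

\subsection{Statement}
The aim of this section is the following result.

\begin{Proposition}\label{Proposition:Puiseux}
There are an integer $m\geq1$ and a holomorphic map $t\mapsto g_t$ from a disc about $0\in\CC$ into $\XXX_a$ such that $g_t=G_{R-t^m}$ for small $t\geq0$. For every $t$ in the disc, $g_t$ is a solution at $R-t^m$.
\end{Proposition}

The proof is completed in \S\ref{subsection:PuiseuxProof}. We use a simple uniqueness principle here and again in \S\ref{section:Separation}.

\begin{Lemma}\label{Lemma:Liouville}
If $h=r\,h*\mu$ and $\sum_u|h(u)|G_r(u^{-1})<\infty$, then $h=0$.
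\end{Lemma}
\proof For every $n$ we have $|h(x)|\leq r^n\sum_u|h(u)|\mu^{*n}(u,x)$. By \eqref{equation:Harnack} the right side is summable over $n$. \qed

\subsection{Reduction to finitely many unknowns}
By Lemma \ref{Lemma:Halving}, the operator
$$h\mapsto R\,\one_{\{|x|>L\}}\bigl(\QQQ(h,G_R)+\QQQ(G_R,h)\bigr)$$
has norm at most $Ce^{-aL/2}$ on $\XXX_a$. Fix $L\geq2K$ making this norm at most $1/2$. Identify the functions on $\{|x|\leq L\}$ with $\CC^N$, and let $\pi:\XXX_a\to\CC^N$ be restriction.

Regard the equations \eqref{equation:Midpoint} with $|x|>L$ as equations for the values of $g$ on $\{|x|>L\}$, with parameters $z$ and $y=\pi g$. At $(R,G_R)$ their derivative in those unknowns is invertible, by the choice of $L$. The holomorphic implicit function theorem in Banach spaces gives a holomorphic map $\Xi$ from a neighborhood of $(R,\pi G_R)$ in $\CC\times\CC^N$ into $\XXX_a$. It satisfies $\pi\,\Xi(z,y)=y$, and near $(R,G_R)$ these equations hold exactly when $g=\Xi(z,\pi g)$.

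Let $\ZZZ$ be the set of $(z,y)$ in this neighborhood for which $\Xi(z,y)$ satisfies \eqref{equation:Linear}. It is the common zero set of a family of holomorphic functions, hence an analytic set. For $|z|\leq R$ with $z$ near $R$, the point $\gamma(z)=(z,\pi G_z)$ lies in $\ZZZ$ and $\Xi(\gamma(z))=G_z$.

\begin{Lemma}\label{Lemma:Jacobian}
Let $r<R$ be close to $R$. Near $\gamma(r)$ the set $\ZZZ$ coincides with the smooth curve $z\mapsto\gamma(z)$.
\end{Lemma}
\proof Suppose that $\dot y\in\CC^N$ is annihilated by the $y$-derivatives at $\gamma(r)$ of all the functions defining $\ZZZ$. Put $h=\partial_y\Xi(\gamma(r))\dot y\in\XXX_a$. Then $h=r\,h*\mu$, and
$$h(x)=r\,\QQQ(h,G_r)(x)+r\,\QQQ(G_r,h)(x)\qquad(|x|>L).$$
Since $G_r\in\XXX_0$, Lemma \ref{Lemma:Halving} shows that $h\in\XXX_\alpha$ implies $h\in\XXX_{\alpha/2}$. So $h\in\XXX_\alpha$ for all $\alpha\in(0,a]$.

A path from $u$ to $e$ has at least $|u|$ steps, so $G_r(u^{-1})\leq(r/R)^{|u|}G_R(u^{-1})$. Choose $\alpha<\log(R/r)$. Then \eqref{equation:SphereBound} gives $\sum_u|h(u)|G_r(u^{-1})<\infty$. By Lemma \ref{Lemma:Liouville}, $h=0$, and so $\dot y=\pi h=0$.

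Thus some $N$ of the defining functions have an invertible Jacobian in $y$. Their common zero set near $\gamma(r)$ is a graph over $z$. It contains $\ZZZ$, which in turn contains the graph $\gamma$. \qed

\subsection{Proof of Proposition \ref{Proposition:Puiseux}}\label{subsection:PuiseuxProof}
We use the local structure of analytic sets \cite[Chap. 1]{Chirka}. Near $\gamma(R)$, the set $\ZZZ$ is a finite union of pure-dimensional sets representing the irreducible components of its germ. The one-dimensional components meet each other only at $\gamma(R)$, and each of them is the homeomorphic image of a disc under a holomorphic map.

By Lemma \ref{Lemma:Jacobian}, the points $\gamma(r)$ with $r<R$ near $R$ lie only on one-dimensional components. They form a connected arc, so they lie on a single one. Let $t\mapsto(z(t),y(t))$ parametrize it, with $t=0$ corresponding to $\gamma(R)$. The function $z(t)$ is not constant, so after a change of parameter $z(t)=R-t^m$. The arc lifts to a continuous $m$th root of $R-r$. After multiplying $t$ by a root of unity, this is the positive root.

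Put $g_t=\Xi(z(t),y(t))$. Then $g_t=G_{R-t^m}$ for small $t\geq0$. For such $t$ the equations \eqref{equation:Linear} and \eqref{equation:Quadratic} hold at $(R-t^m,g_t)$. Each of them is holomorphic in $t$, so they hold throughout the disc. \qed

\section{Separation of solutions}\label{section:Separation}

\subsection{Statement}
The following estimate controls the ramification in Proposition \ref{Proposition:Puiseux}.

\begin{Proposition}\label{Proposition:Separation}
There is $c_*>0$ such that the following holds for all $r<R$ close to $R$. If $g$ is a solution at $r$ and $\|g-G_r\|_a\leq c_*/\eta(r)$, then $g=G_r$.
\end{Proposition}

The proof compares two exponential rates. The sums $\sigma_n(r)$ decay at rate at least $c/\eta(r)$, while the ratio $g/G_r$ grows at rate at most $C\|g-G_r\|_a$.

\subsection{Two consequences of Ancona's inequality}

\begin{Lemma}\label{Lemma:Rates}
For $r<R$ close to $R$,
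\begin{align}
\label{equation:Compare}G_R(x)&\leq Ce^{a|x|}G_r(x),\\
\label{equation:Decay}\sigma_n(r)&\leq Ce^{-c_1n/\eta(r)},
\end{align}
where $c_1>0$ does not depend on $r$.
\end{Lemma}
\proof Given $p\geq1$, cut a geodesic word for $x$ into $k\leq|x|/p+1$ pieces $y_i$ of length at most $p$. If $r$ is close enough to $R$ in terms of $p$, then $G_R(y_i)\leq2G_r(y_i)$. By \eqref{equation:Ancona} and \eqref{equation:Super},
$$G_R(x)\leq C^k\prod_iG_R(y_i)\leq(2C)^k\prod_iG_r(y_i)\leq(2C^2)^kG_r(x),$$
with $C$ independent of $p$. A large $p$ gives \eqref{equation:Compare}.

Inequality \eqref{equation:Ancona} also gives $\sigma_{n+p}\leq C_0\sigma_n\sigma_p$ for some $C_0\geq1$. As $\sum_n\sigma_n=\eta\geq1$, there is $1\leq p\leq3C_0\eta$ with $C_0\sigma_p\leq1/2$. Then $\sigma_{kp+j}\leq2^{-k}\sigma_j$, and \eqref{equation:Decay} follows from \eqref{equation:SphereBound}. \qed

\subsection{Proof of Proposition \ref{Proposition:Separation}}
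Write $G=G_r$, $f=g-G$ and $\Delta=\|f\|_a$. We may assume $0<\Delta\leq c_*\leq1$. By \eqref{equation:Compare},
\begin{equation}\label{equation:fBound}
|f(x)|\leq C\Delta e^{2a|x|}G(x).
\end{equation}
Define
$$\psi(n)=\max\Bigl\{1,\ \max_{|x|\leq n}|g(x)|/G(x)\Bigr\}.$$
Then $\psi(n)\leq Ce^{2an}$. We will replace the rate $2a$ by a multiple of $\Delta$.

\subsubsection{A telescoping identity}
Let $|x|=n\geq4K$. Put $s_i=3Ki$ for $i=1,\dots,k$, where $k$ is maximal with $s_k\leq n-K$. Write $b_i=b_{x,s_i}$, $W_i=W_{x,s_i}$ and $B_i=rB_{x,s_i}$. We have $b_i(e)=0$ and $b_i(x)=1$. Moreover $b_i=1$ on $W_{i+1}$, and $b_{i+1}=0$ on $W_i$. Equation \eqref{equation:Quadratic}, applied to $g$ and to $G$, therefore gives
$$g(e,u')=(gB_ig)(e,u')\quad(u'\in W_{i+1}),\qquad G(v,x)=(GB_{i+1}G)(v,x)\quad(v\in W_i),$$
where juxtaposition denotes the product of kernels. It also gives $g(x)=(gB_kg)(e,x)$ and $G(x)=(GB_1G)(e,x)$.

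Put $D_i=(gB_iG)(e,x)$. The preceding identities yield
\begin{align*}
D_1-G(x)&=(fB_1G)(e,x),\\
D_{i+1}-D_i&=(gB_ifB_{i+1}G)(e,x),\\
g(x)-D_k&=(gB_kf)(e,x).
\end{align*}
The left sides add up to $f(x)$. The estimates below, which also apply with $g$ or $G$ in place of $f$ and $1$ in place of $\Delta$, show that all these sums converge absolutely.

\subsubsection{Estimate of the terms}
The general term of $(gB_ifB_{i+1}G)(e,x)$ is
\begin{equation}\label{equation:Term}
g(u)\,B_i(u,v)\,f(v,u')\,B_{i+1}(u',v')\,G(v',x),
\end{equation}
with $u=x_{s_i}w$ and $v$ in $W_i$, and $u'=x_{s_{i+1}}w'$ and $v'$ in $W_{i+1}$. We have $(u'|x)-(v|x)\geq K>\delta$. So \eqref{equation:FourPoint} gives $(v|u')\leq(v|x)+\delta\leq s_i+K+\delta$. Together with \eqref{equation:WallLength}, this bounds $(v|u')_{x_{s_i}}$ by a constant. By \eqref{equation:Ancona}, \eqref{equation:Harnack} and \eqref{equation:fBound},
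$$|f(v,u')|\leq C\Delta e^{2a(|w|+|w'|)}G(w^{-1})G(w').$$
For the other factors we use $|g(u)|\leq\psi(s_i+|w|)G(u)$ with \eqref{equation:WallAncona} and \eqref{equation:WallDecay}. Since $G(x_{s_i})G(x_{s_{i+1}},x)\leq CG(x)$, the modulus of \eqref{equation:Term} is at most
$$C\Delta\,G(x)\,\psi(s_i+|w|)\,H_r(w)H_r(w')\,e^{-8a(|w|+|w'|)}.$$
Summing with the help of \eqref{equation:SphereBound}, we find
$$|D_{i+1}-D_i|\leq C\Delta\,G(x)\sum_{j\geq0}e^{-8aj}\psi(s_i+j).$$
The two end terms obey the same bound, with $i=1$ and $i=k$ respectively. This follows directly from \eqref{equation:Key} and \eqref{equation:fBound}, because $s_1$ and $n-s_k$ are at most $4K$. For $|x|<4K$ we simply have $|f(x)|\leq C\Delta G(x)$. Altogether,
\begin{equation}\label{equation:Gronwall}
\psi\leq1+\Delta\KKK\psi,\qquad\mbox{where}\quad(\KKK\psi)(n)=C\sum_{s=0}^n\sum_{j\geq0}e^{-8aj}\psi(s+j).
\end{equation}

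\subsubsection{Completion of the proof}
Write $E_\beta(n)=e^{\beta n}$. There is a constant $C_1$ such that $\KKK E_\beta\leq(C_1/\beta)E_\beta$ for $0<\beta\leq2a$. Take $\beta=2C_1\Delta$. If $c_*$ is small, then $\beta\leq2a$ and $\beta<c_1/\eta(r)$. The operator $\KKK$ preserves inequalities, so iterating \eqref{equation:Gronwall} gives
$$\psi\leq\sum_{j<J}(\Delta\KKK)^jE_\beta+C(\Delta\KKK)^JE_{2a}\leq2E_\beta+C2^{-J}E_{2a}.$$
Letting $J\to\infty$, we get $\psi\leq2E_\beta$. By \eqref{equation:Decay},
$$\sum_u|f(u)|G(u^{-1})\leq3\sum_ne^{\beta n}\sigma_n(r)<\infty.$$
Both $g$ and $G$ satisfy \eqref{equation:Linear}, so $f=r\,f*\mu$. Lemma \ref{Lemma:Liouville} gives $f=0$. \qed

\section{Completion of the proof of the theorem}\label{section:Endgame}
It remains to prove Proposition \ref{Proposition:SquareRoot}. Take $g_t$ from Proposition \ref{Proposition:Puiseux}. Replacing $t$ by $t^2$, we may assume that $m=2l$ is even. Lemma \ref{Lemma:Tripod} with $r_1=R$ gives $1/\eta(R-t^m)\geq ct^l$. Proposition \ref{Proposition:Separation} therefore yields, for small $t>0$:
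\begin{equation}\label{equation:Gap}
\mbox{every solution $g\neq g_t$ at $R-t^m$ satisfies $\|g-g_t\|_a\geq c\,t^l$.}
\end{equation}

\subsection{There are at most two sheets}
Expand $g_t=\sum_kf_kt^k$ with $f_k\in\XXX_a$. For each $x$, Lemma \ref{Lemma:Tripod} gives $g_t(x)-g_0(x)=O(t^l)$ as $t\downarrow0$. Hence $f_k=0$ for $0<k<l$.

Let $\zeta^l=1$. Then $g_{\zeta t}$ is a solution at $R-t^m$, and $\|g_{\zeta t}-g_t\|_a=O(t^{l+1})$. By \eqref{equation:Gap}, $g_{\zeta t}=g_t$ for small $t>0$. So $f_k=0$ unless $l$ divides $k$. With $h_k=f_{kl}$ we obtain
$$G_z=\sum_{k=0}^\infty h_k\,(R-z)^{k/2},$$
with convergence in $\XXX_a$. This holds first for real $z<R$ near $R$, and then by analytic continuation.

\subsection{There are exactly two sheets}
Suppose that $h_1=0$. Then the preceding argument applies to every $\zeta$ with $\zeta^m=1$. It shows that $h_k=0$ for all odd $k$, so $G_z(e)$ is holomorphic at $R$. This contradicts Pringsheim's theorem, since the coefficients of $G_z(e)$ are nonnegative. Thus $h_1\neq0$.

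Because $G_r(x)$ increases with $r$, we have $h_1\leq0$. Comparing coefficients of $\sqrt{R-z}$ in \eqref{equation:Linear} gives $h_1=R\,h_1*\mu$. Choose $u$ with $h_1(u)<0$. For any $x$ there is $n$ with $\mu^{*n}(u,x)>0$, and then
$$h_1(x)\leq R^nh_1(u)\,\mu^{*n}(u,x)<0.$$
This proves Proposition \ref{Proposition:SquareRoot}, and hence Theorem \ref{Theorem:Main}. \qed

\begin{thebibliography}{99}

\bibitem{Ancona} A. Ancona, {\em Positive harmonic functions and hyperbolicity}, in: Potential Theory---Surveys and Problems, Lecture Notes in Math. 1344, Springer, 1988, 1--23.

\bibitem{Anderson} G. W. Anderson, {\em Preservation of algebraicity in free probability}, arXiv:1406.6664.

\bibitem{Aomoto} K. Aomoto, {\em Spectral theory on a free group and algebraic curves}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 31} (1984), 297--318.

\bibitem{BH} M. R. Bridson and A. Haefliger, {\em Metric Spaces of Non-Positive Curvature}, Springer, 1999.

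\bibitem{BS} S. Buyalo and V. Schroeder, {\em Elements of Asymptotic Geometry}, European Mathematical Society, 2007.

\bibitem{Cartwright} D. I. Cartwright, {\em Singularities of the Green function of a random walk on a discrete group}, Monatsh. Math. {\bf 113} (1992), 183--188.

\bibitem{Chevalier} G. Chevalier, {\em Asymptotic expansion of passage probability for finite-range random walk on free groups}, arXiv:2507.15392.

\bibitem{Chirka} E. M. Chirka, {\em Complex Analytic Sets}, Kluwer, 1989.

\bibitem{FS} P. Flajolet and R. Sedgewick, {\em Analytic Combinatorics}, Cambridge University Press, 2009.

\bibitem{GGPY} I. Gekhtman, V. Gerasimov, L. Potyagailo and W. Yang, {\em Martin boundary covers Floyd boundary}, Invent. Math. {\bf 223} (2021), 759--809.

\bibitem{GerlWoess} P. Gerl and W. Woess, {\em Local limits and harmonic functions for nonisotropic random walks on free groups}, Probab. Theory Related Fields {\bf 71} (1986), 341--355.

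\bibitem{Gouezel} S. Gou\"ezel, {\em Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. {\bf 27} (2014), 893--928.

\bibitem{GouezelLalley} S. Gou\"ezel and S. P. Lalley, {\em Random walks on co-compact Fuchsian groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 46} (2013), 129--173; arXiv:1107.5591.

\bibitem{dlH} P. de la Harpe, {\em Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 307} (1988), 771--774.

\bibitem{Jolissaint} P. Jolissaint, {\em Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. {\bf 317} (1990), 167--196.

\bibitem{Lalley93} S. P. Lalley, {\em Finite range random walk on free groups and homogeneous trees}, Ann. Probab. {\bf 21} (1993), 2087--2130.

\bibitem{Lalley04} S. P. Lalley, {\em Algebraic systems of generating functions and return probabilities for random walks}, in: Dynamics and Randomness II, Kluwer, 2004, 81--122.

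\bibitem{Woess87} W. Woess, {\em Context-free languages and random walks on groups}, Discrete Math. {\bf 67} (1987), 81--87.

\bibitem{WoessBook} W. Woess, {\em Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.

\end{thebibliography}
\end{document}
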